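\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\K}{\mathcal K}
\newcommand{\HH}{\mathcal H}
\newcommand{\Z}{\mathbb Z}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\dd}{\mathfrak d}
\newcommand{\uK}{\underline{K}}
\newcommand{\hd}[1]{\medskip\noindent{\bf #1}\ \ }
\newcommand{\sect}[1]{\bigskip\bigskip\noindent{\large\bf #1}\par\nopagebreak\bigskip}
\begin{document}

\begin{center}
{\Large\bf On the AF Factorization of Almost Representations\\ of Nuclear C$^*$-Algebras}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{5mm}

\begin{quote}
{\small {\sc Abstract.} Let $A$ be a separable nuclear C$^*$-algebra whose quotients satisfy the UCT. We show that there is one $*$-homomorphism from $A$ to an AF algebra through which every $*$-homomorphism $A\to\prod M_{k_n}/\bigoplus M_{k_n}$ factors. This follows from a structure theorem: every sufficiently good almost representation of $A$ is close in operator norm to a block diagonal one, with blocks of size bounded independently of the dimension. The theorem applies, for example, to any finite number of almost commuting Hermitian matrices.}
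\end{quote}
\vspace{3mm}

An embedding into an AF algebra provides finite dimensional approximations of a very rigid kind. For a given accuracy only finitely many matrix blocks are needed, and the later approximations are close to direct sums of these blocks. Quasidiagonality provides finite dimensional approximations with no structure at all. Pimsner ([Pi]) and Brown ([Br]) showed that the second property implies the first for crossed products by $\Z$ of commutative algebras and of AF algebras. Blackadar and Kirchberg ([BK]) asked whether it does so for all separable exact C$^*$-algebras.

The positive results on this question, among them [Sp], [Da2], [Oz], [Ga] and [Sc2] (see the survey [Sc3]), are existence theorems. Each produces one well behaved family of approximations. We will show that for a large class of nuclear algebras \emph{every} approximation is well behaved.

\hd{Definition 0.1} A C$^*$-algebra is \emph{residually UCT} if it is separable and nuclear, and it and all its quotients satisfy the universal coefficient theorem of [RS]. A map $\varphi$ is \emph{$(G,\delta)$-multiplicative} if it is completely positive and contractive (c.p.c.) and $\|\varphi(ab)-\varphi(a)\varphi(b)\|<\delta$ for all $a,b\in G$.

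\medskip
No assumption is made on the traces or the ideal lattice. Our main result is the following.

\hd{Theorem 0.2} {\em Let $A$ be residually UCT.
\begin{enumerate}
\item For every finite set $F\subset A$ and $\epsilon>0$ there are a finite set $G\subset A$, $\delta>0$ and $N\in\mathbb N$ with the following property. For every $k$ and every $(G,\delta)$-multiplicative map $\varphi:A\to M_k$ there are projections $r_1,\dots,r_m\in M_k$ of rank at most $N$, with sum $1$, such that
\[
\Big\|\varphi(a)-\sum_i r_i\varphi(a)r_i\Big\|<\epsilon,\qquad a\in F.
\]
\item There are an AF algebra $B$ and a $*$-homomorphism $\Theta:A\to B$ such that, for every sequence $(k_n)$, every $*$-homomorphism $A\to\prod M_{k_n}/\bigoplus M_{k_n}$ is the composition of $\Theta$ with a $*$-homomorphism on $B$.
\end{enumerate}}

The map $\varphi$ in (1) is not amplified, and nothing is added to it. By (2), $\Theta$ is injective when $A$ is quasidiagonal, so such an $A$ is AF embeddable. But the theorem says a great deal even when AF embeddability is obvious. Take $A=C([-1,1]^l)$. Lin ([Li1]) proved that two almost commuting Hermitian contractions are close to simultaneously diagonal ones, uniformly in the dimension. This fails for three or more ([Vo1], [Dav]; see [ES] for the scope of Lin's theorem). Theorem 0.2 shows that it becomes true for any number of matrices once ``diagonal'' is replaced by ``block diagonal with bounded blocks''. This appears to be new.

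The closest earlier results are of two kinds. Stable uniqueness theorems ([Li2], [DE]) and the approximation theorem of [Da1] control a map after a large direct summand has been added. The classification theorems of [Sc2], [CGSTW] and [HW] need no such summand, but they concern full maps, in which every nonzero element occupies a fixed proportion of the dimension. In a general almost representation the ranks of different elements have different orders of magnitude, and infinitely many orders may occur. Our task is to pass from one order of magnitude to all of them.

We do not remove the UCT hypothesis, so the question of Blackadar and Kirchberg remains open in general (see Remark 5.5).

\medskip
In Section 1 we describe the ultrapower in which we work and state the results that we quote.

In Section 2 we treat algebras with a single order of magnitude, using [CGSTW] and [HW], and deduce a stabilization lemma.

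In Section 3 we cut an algebra along an ideal by almost central projections. Lifting a quotient by splitting an absorbing extension is an idea of Schafhauser ([Sc1]). The use of trivial absorbing extensions to obtain almost central projections goes back to [Sa] and [BD].

In Section 4 we prove Theorem 0.2 by applying the cut to a minimal counterexample.

In Section 5 we give applications to matrices, crossed products and nilpotent groups.

\sect{Section 1: Preliminaries}

We write $A^+$ for $A$ with a new unit adjoined. AF algebras are separable. The separable nuclear UCT algebras include those of type I. They are closed under stable isomorphism, countable inductive limits and crossed products by $\Z$, and they have the two out of three property for extensions ([RS], [Bl]). Hence the residually UCT algebras are closed under ideals, quotients, hereditary subalgebras and extensions.

Let $\K$ be the compact operators on $\ell^2$ and let $\omega$ be a free ultrafilter on $\mathbb N$. {\em Throughout the paper $M$ denotes the norm ultrapower $\K_\omega$.} A projection $p\in M$ is represented by finite rank projections, so it has a rank $\rk p$ in the totally ordered group $\Z^\omega$. We say that $p$ has \emph{infinite rank} if $\rk p>n$ for all $n\in\mathbb N$. For a nonzero projection $q$, let $J_q$ be the closed ideal it generates, and put
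\[
\Lambda_q=\{x\in\Z^\omega: |x|\le n\rk q\text{ for some }n\in\mathbb N\}.
\]
The next fact is checked coordinatewise.

\hd{Fact 1.1} {\em
(a) Every separable subset of $M$ lies in a corner $pMp$, and $pMp$ is an ultraproduct of matrix algebras. Projections of equal rank are unitarily equivalent in $M^+$. There are projections of any nonnegative rank orthogonal to a given projection.

(b) A projection $p$ lies in $J_q$ if and only if $\rk p\in\Lambda_q$. In particular the ideals $J_q$ form a chain. The rank identifies $K_0(M)$ with $\Z^\omega$ and $K_0(J_q)=K_0(qMq)$ with $\Lambda_q$. The $K_1$ groups vanish.

(c) Let $a\in M$ be positive, with positive representative $(a_n)$, and let $t>0$. The projection $f=(\chi_{[t,\infty)}(a_n))$ lies in the ideal generated by $a$. It satisfies $(a-t)_+\in fMf$, $faf\ge tf$ and $\|a(1-f)\|\le t$. We call $f$ a spectral projection of $a$ at $t$.

(d) Two $*$-homomorphisms from a separable algebra to $M$ which are approximately unitarily equivalent in $M^+$ are unitarily equivalent.}

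\medskip
Elliott's argument for AF algebras, together with (a) and (d), gives the following.

\hd{Fact 1.2} {\em If $B$ is AF, every positive homomorphism $K_0(B)\to\Z^\omega$ is induced by a $*$-homomorphism $B\to M$, which is unique up to unitary equivalence.}

\hd{Lemma 1.3} {\em Let $B_0\subset M$ be AF and let $\Lambda\subset\Z^\omega$ be a countable subgroup containing $\rk K_0(B_0)$. There is an AF algebra $B_1$ with $B_0\subset B_1\subset M$ such that $\rk:K_0(B_1)\to\Lambda$ is an order isomorphism.}

\hd{Proof} Being totally ordered, $\Lambda$ is a dimension group. Let $B$ be the stable AF algebra with $K_0(B)=\Lambda$. Choose $\iota:B_0\to B$ inducing $\rk$, and $j:B\to M$ inducing the inclusion of $\Lambda$. The map $j$ kills no nonzero projection, so it is injective. By Fact 1.2 we may conjugate $j$ so that $j\iota$ is the inclusion of $B_0$. Put $B_1=j(B)$. $\Box$

\hd{Lemma 1.4} {\em If $q$ has infinite rank, there is a group homomorphism $r:\Z^\omega\to\Lambda_q$ which is the identity on $\Lambda_q$.}

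\hd{Proof} The group $\Delta=\bigcap_m m\Z^\omega$ is a rational vector space, and $\Delta\cap\Lambda_q$ is a subspace. Let $\Delta'$ be a complementary subspace. Choose $m_n\to\infty$ along $\omega$ with $m_n!\le\operatorname{rank}q_n$ for $\omega$-almost all $n$. Reducing the $n$th coordinate modulo $m_n!$ shows that $\Z^\omega=\Lambda_q+\Delta$. Thus $\Z^\omega=\Lambda_q\oplus\Delta'$. $\Box$

\medskip
We use the following forms of the theorems of Voiculescu and Kasparov.

\hd{Fact 1.5} {\em Let $C$ be separable and nuclear. Let $\pi$ be a faithful unital representation of $C^+$ on a separable Hilbert space $\HH$, whose image contains no nonzero compact operator.

(a) {\rm([BO, Section 1.7])} If $\gamma:C\to M_l$ is c.p.c. and $P$ is a finite rank projection, then $\gamma$ is a point-norm limit of maps $V^*\pi(\cdot)V$, with $V:\mathbb C^l\to(1-P)\HH$ an isometry.

(b) {\rm([BO, Theorem 7.2.5])} If $C$ is quasidiagonal, there are finite rank projections $P_n\nearrow1$ with $\|[P_n,\pi(c)]\|\to0$ for all $c\in C$.

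(c) {\rm([Ka])} If $D$ is unital and $\sigma$ is a representation of $C$ on a countably generated Hilbert $D$-module, then $\sigma\oplus(\pi\otimes1)$ is unitarily equivalent, modulo compact operators, to the representation $\pi\otimes1$ on $\HH\otimes D$.}

\medskip
By the Choi--Effros theorem, c.p.c. maps from a separable nuclear algebra to $M$ lift to sequences of c.p.c. maps into $\K$. In particular a separable nuclear subalgebra of $M$ is quasidiagonal.

Let $\uK$ denote total K-theory, that is, the groups $K_*(\,\cdot\,)$ and $K_*(\,\cdot\,;\Z/m)$ with their Bockstein operations. In the next two theorems $C$ is unital, separable and nuclear and satisfies the UCT.

\hd{Theorem 1.6}([CGSTW, Theorem B]) {\em Let $B$ be a unital, simple, infinite dimensional AF algebra with a unique tracial state $\tau_B$. Let $\tau$ be a faithful tracial state on $C$, and let $\kappa:\uK(C)\to\uK(B)$ be a unit preserving morphism with $(\tau_B)_*\kappa=\tau_*$ on $K_0(C)$. There is a unital embedding $\psi:C\to B$ with $\uK(\psi)=\kappa$ and $\tau_B\psi=\tau$. It is unique up to approximate unitary equivalence.}

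\medskip
The invariant in [CGSTW] also includes Hausdorffized algebraic $K_1$, which is zero for such $B$.

\hd{Theorem 1.7}([HW, Theorem B]) {\em Two unital full $*$-homomorphisms from $C$ to a norm ultraproduct of matrix algebras which agree on the trace and on $\uK$ are unitarily equivalent.}

\medskip
Here a unital map is full as soon as its composition with the limit trace is faithful.

Finally we introduce the quantity to be estimated. Let $A$ be separable and nuclear, and fix a finite self-adjoint subset $F$ of its unit ball. For a c.p.c. map $\varphi$ from $A$ to $\K$ or $M$, put
\[
\dd_N(\varphi)=\inf_D\max_{a\in F}\operatorname{dist}(\varphi(a),D),\qquad \dd(\varphi)=\inf_N\dd_N(\varphi),
\]
where $D$ runs over the C$^*$-subalgebras of dimension at most $N$. Changing $\varphi$ by at most $\eta$ on $F$ changes these numbers by at most $\eta$. Finite dimensional subalgebras of $M$ lift, and an ultraproduct of algebras of dimension at most $N$ has dimension at most $N$. So if $\varphi:A\to M$ is represented by $(\varphi_n)$, then
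\begin{equation}\tag{1}
\dd_N(\varphi)=\lim_\omega\dd_N(\varphi_n).
\end{equation}
If $\varphi$ and $\varphi'$ take values in orthogonal corners $pMp$ and $p'Mp'$, then
\begin{equation}\tag{2}
\dd(\varphi+\varphi')\le\max\{\dd(\varphi),\dd(\varphi')\}.
\end{equation}
Indeed, by Fact 1.1(a) the two approximating algebras can be moved into orthogonal corners by partial isometries which act as the identity on $p$ and on $p'$, respectively.

Fix also $\epsilon>0$. Call an ideal $I\subset A$ \emph{bad} if some $*$-homomorphism $\varphi:A\to M$ has $\varphi(I)=0$ and $\dd(\varphi)\ge\epsilon$.

\hd{Lemma 1.8} {\em Let $\varphi^{(j)}:A\to M$ be an asymptotically multiplicative sequence of c.p.c. maps with $\varphi^{(j)}(a)\to0$ for all $a\in I$. If $\limsup_j\dd(\varphi^{(j)})\ge\epsilon$, then $I$ is bad.}

\hd{Proof} Pass to a subsequence along which the upper limit is a limit, and lift each $\varphi^{(j)}$ to c.p.c. maps into $\K$. By (1) and separability we can choose one coordinate $\psi_j$ of each lift such that $(\psi_j)$ is asymptotically multiplicative, tends to zero on $I$, and satisfies $\dd_j(\psi_j)\ge\dd(\varphi^{(j)})-1/j$. The resulting $*$-homomorphism $\psi:A\to M$ kills $I$. By (1), $\dd_N(\psi)\ge\epsilon$ for every $N$. $\Box$

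\sect{Section 2: Algebras of a Single Scale}

\hd{Definition 2.1} A subalgebra $I\subset M$ has a \emph{single scale} if there is a nonzero projection $e$ such that $I\subset J_e$, and such that $e\in J_q$ whenever $I\cap J_q\ne0$.

\medskip
Suppose that this holds, and let $p\in J_e$ be a projection with $\rk p\ge\rk e$. Then the limit trace of $pMp$ is faithful on $I\cap pMp$. For if $a\ge0$ has trace zero and $f$ is a spectral projection of $a$ at $t>0$, then $f$ has trace zero. So $e$ is not in the ideal generated by $f$, and hence $(a-t)_+=0$. Conversely, Fact 1.1(b),(c) show that a subalgebra of $eMe$ on which the limit trace is faithful has a single scale. Note that in general the trace on $I$ is unbounded.

\hd{Proposition 2.2} {\em A residually UCT subalgebra $I\subset M$ with a single scale is contained in an AF subalgebra of $M$.}

\hd{Proof} If $e$ has finite rank, then $J_e$ is generated by a projection $f$ with $fMf=\mathbb Cf$. So $J_e$ is an algebra of compact operators, and $I$ is itself AF. Assume from now on that $e$ has infinite rank.

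Let $h\in I$ be strictly positive, and let $I_n$ be the hereditary subalgebra of $I$ generated by $(h-1/n)_+$. These algebras satisfy the UCT, increase, and have dense union. Let $f_n$ be a spectral projection of $h$ at $1/n$. Choose projections $e_n\in J_e$ with $e_n\ge f_n$ and
\[
\rk e_n\ge2\rk f_n,\qquad \rk e_{n+1}\ge2\rk e_n,\qquad \rk e_1\ge\rk e.
\]
The inclusion of $I_n$ extends to a unital map $\varphi_n:I_n^+\to e_nMe_n$. Let $\tau_n$ be its composition with the limit trace. It is faithful on $I_n$, and $e_n-f_n$ has positive trace, so $\tau_n$ is faithful on $I_n^+$.

We next build the AF algebra. Define $t:\Lambda_e\to\mathbb R$ by $t(x)=\lim_\omega x/\rk e$. Choose a countable pure subgroup $\Lambda\subset\Lambda_e$ which contains $1$, all the $\rk e_n$ and the image of $K_0(I)$, and for which $t(\Lambda)$ is dense. With positive cone $\{0\}\cup\{t>0\}$, this is a simple dimension group whose states are the multiples of $t$. Let $B$ be the corresponding stable AF algebra ([EHS]). By Fact 1.2 there is an embedding $j:B\to J_e$ inducing the inclusion of $\Lambda$. Choose increasing projections $g_n\in B$ of class $\rk e_n$.

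Both $B$ and $J_e$ have torsion free $K_0$ and zero $K_1$. Their odd groups with coefficients therefore vanish. Their even groups with coefficients in $\Z/m$ are $\Lambda/m\Lambda$ and $\Lambda_e/m\Lambda_e=\Z/m$. Since $\Lambda$ is pure and contains $1$, $j$ induces an isomorphism between these. So $\uK(j)$ is injective, and its image contains the image of $\uK(I)$. Thus the inclusion $I\subset J_e$ induces $\uK(j)\circ\kappa$ for a morphism $\kappa:\uK(I)\to\uK(B)$.

Restrict $\kappa$ to $\uK(I_n)$ and extend it to $\uK(I_n^+)$ by $[1]\mapsto[g_n]$. This morphism is compatible with $\tau_n$, so Theorem 1.6 realizes the pair by a unital embedding $\psi_n:I_n^+\to g_nBg_n$. The restrictions of $\psi_n$ and $\psi_{n+1}$ to $I_n$ have unital extensions $I_n^+\to g_{n+1}Bg_{n+1}$. These have the same total K-theory and the same faithful trace, so they are approximately unitarily equivalent. After conjugating the $\psi_n$ one at a time, we may therefore assume that they converge pointwise on $\bigcup I_n$. The limit extends to a $*$-homomorphism $\psi:I\to B$.

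Since $j(g_n)$ and $e_n$ have the same rank, Theorem 1.7 shows that $j\psi_n|_{I_n}$ is unitarily equivalent to the inclusion of $I_n$. So $j\psi$ is approximately unitarily equivalent to the inclusion of $I$. By Fact 1.1(d), $I$ lies in a unitary conjugate of $j(B)$. $\Box$

\medskip
The following stabilization lemma is a relative of the stable uniqueness theorems of [Li2] and [DE]. For maps $\alpha:A\to pMp$ and $\gamma:A\to M_l$, we regard $\alpha\oplus(\gamma\otimes p)$ as a map into $M$ by choosing $l$ further orthogonal copies of $p$.

\hd{Lemma 2.3} {\em Let $A$ be residually UCT and quasidiagonal, let $F$ be as in Section 1, and let $\eta>0$. There are a c.p.c. map $\gamma:A\to M_l$, a finite set $G\subset A$ and $\delta>0$ such that
\begin{enumerate}
\item[(a)] $\|\gamma(a^*a)-\gamma(a)^*\gamma(a)\|<\eta^2$ for $a\in F$;
\item[(b)] $\dd(\alpha\oplus(\gamma\otimes p))\le\eta$ for every projection $p\in M$ and every $(G,\delta)$-multiplicative map $\alpha:A\to pMp$.
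\end{enumerate}}

\hd{Proof} Choose asymptotically multiplicative, asymptotically isometric c.p.c. maps $\gamma_j:A\to M_{l_j}$, all satisfying (a). Put
\[
E=\{(\gamma_j(a))_j:a\in A\}+\bigoplus M_{l_j}\subset\prod M_{l_j}.
\]
This is an extension of $A$ by $\bigoplus M_{l_j}$, so it is residually UCT. Write $x\mapsto\bar x$ for the quotient map. Let $\sigma_n$ be the representation of $E$ containing $2^{n-j}l_1\cdots l_n/l_j$ copies of the $j$th coordinate, for $1\le j\le n$. Put $\tilde\gamma_n(a)=\sigma_n((\gamma_j(a))_j)$. Each $\tilde\gamma_n$ satisfies (a).

We claim that there are $n$, $G$ and $\delta$ such that
\[
\dd_n(\alpha\oplus(\tilde\gamma_n\otimes1_k))<\eta
\]
for all $k$ and all $(G,\delta)$-multiplicative $\alpha:A\to M_k$. If not, there is an asymptotically multiplicative sequence $\alpha_n:A\to M_{k_n}$ violating the inequality for every $n$. The maps
\[
x\longmapsto\alpha_n(\bar x)\oplus(\sigma_n(x)\otimes1_{k_n})
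\]
define a $*$-homomorphism $\Phi$ from $E$ to a corner of $M$. The $j$th coordinate occupies at least the fraction $2^{-j}$ of the dimension, so the limit trace is faithful on $E$. By Proposition 2.2, $\Phi(E)$ lies in an AF algebra. Applied to the elements $(\gamma_j(a))_j$ with $a\in F$, this contradicts (1).

Take $\gamma=\tilde\gamma_n$ for the $n$ of the claim. Then (b) follows by lifting $\alpha$ and using (1). $\Box$

\sect{Section 3: Cutting Along an Ideal}

In this section $A\subset M$ is residually UCT and $q\in M$ is a projection of infinite rank. We put
\[
I=A\cap J_q,\qquad C=A/I,
\]
and assume that $I\ne A$. Representations of $C$ are also regarded as representations of $A$.

Elements outside $I$ have infinitely larger rank than $q$. The first lemma uses this to find an exact copy of a faithful representation of $C$ inside $M$.

\hd{Lemma 3.1} {\em There is a separable closed subspace $\HH\subset Mq$ with $A\HH\subset\HH$ and $x^*y\in\mathbb Cq$ for all $x,y\in\HH$, which has the following property. When $\HH$ is viewed as a Hilbert space, left multiplication defines a faithful representation $\pi$ of $C^+$ whose image contains no nonzero compact operator.}

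\hd{Proof} Let $\rho$ be a pure state of $A^+\subset M^+$ vanishing on $I$. Given a finite subset of the unit ball of $A^+$ and $\eta>0$, excision ([AAP]) gives $b\in A^+$ with $0\le b\le1$, $\rho(b)=1$ and $\|bab-\rho(a)b^2\|<\eta$ for $a$ in the given set. The image of $b$ in $M^+/J_q$ has norm one.

Represent $b$ by positive contractions $b_n\in\K^+$, and fix $N\in\mathbb N$. For $\omega$-almost all $n$ the rank of $\chi_{[1-\eta,1]}(b_n)$ exceeds $N\operatorname{rank}q_n$, since otherwise $\|b+J_q\|\le1-\eta$. So there are $v_1,\dots,v_N\in M$ with $v_i^*v_j=\delta_{ij}q$ and $\|bv_i-v_i\|\le\eta$. It follows that $\|v_i^*av_j-\delta_{ij}\rho(a)q\|\le5\eta$ on the given set. A diagonal argument now produces an infinite sequence $(v_i)$ in $M$ with
\[
v_i^*av_j=\delta_{ij}\rho(a)q,\qquad a\in A^+.
\]
The closed span $\HH_\rho$ of the sets $A^+v_i$ is a Hilbert space, and $A^+$ acts on it by an infinite multiple of the GNS representation of $\rho$.

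If $\rho$ and $\rho'$ are inequivalent, then $\HH_\rho^*\HH_{\rho'}=0$. Indeed, for each $f\in M^*$ the bounded form $(x,y)\mapsto f(x^*y)$ defines an intertwiner between disjoint representations. Now take the closed span of the $\HH_\rho$ over a countable family of pairwise inequivalent pure states whose GNS representations separate $C^+$. $\Box$

\hd{Proposition 3.2} {\em The algebra $C$ is quasidiagonal. Moreover, there are a subalgebra $B\subset M$ with $I\subset B$ and $AB\subset B$, a unital C$^*$-algebra $D$, an isomorphism $\beta:\K(\HH)\otimes D\to B$, and elements $b(a)\in B$ for $a\in A$, such that
\begin{equation}\tag{3}
(a-b(a))\beta(x)=\beta((\pi(a)\otimes1)x),\qquad x\in\K(\HH)\otimes D.
\end{equation}
If $I$ is contained in an AF subalgebra of $M$, then $B$ may be taken to be AF.}

\hd{Proof} Choose a unit vector $\xi\in\HH$. Replacing $q$ by $\xi\xi^*$ and $\HH$ by $\HH\xi^*$, we may assume that $q\in\HH$. We identify $\K(\HH)$ with the closed span of $\HH\HH^*$ in $M$. It contains $\HH$, and $q$ is one of its minimal projections. Since $I\HH=0$, it is orthogonal to $I$.

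Let $H\subset J_q$ be the hereditary subalgebra of $M$ generated by $I+\K(\HH)$. Consider any C$^*$-algebra $B$ with
\[
I+\K(\HH)\subset B\subset H.
\]
It has a countable approximate unit in $I+\K(\HH)$. As $A$ multiplies $I+\K(\HH)$ into itself, we have $AB\subset B$. Also $A\cap B=I$. So there is an extension
\begin{equation}\tag{4}
0\to B\to A+B\to C\to0.
\end{equation}
Call $B$ \emph{admissible} if $q$ is full in $B$, $K_1(B)=0$, and $\rk$ is injective on $K_0(B)$.

\smallskip
{\em Step 1: there is an admissible $B$ for which (4) has class zero in $KK^1(C,B)$.}

Let $r:\Z^\omega\to\Lambda_q$ be as in Lemma 1.4. Suppose that $B$ is admissible and that
\begin{equation}\tag{5}
r(\rk K_0(A+B))\subset\rk K_0(B).
\end{equation}
Then $r\circ\rk$ gives a left inverse of $K_0(B)\to K_0(A+B)$. Since $K_1(B)=0$, both boundary maps of (4) vanish, and both of the resulting short exact sequences of K-groups split. By the UCT for $C$, which applies to $\sigma$-unital coefficient algebras ([RS, Theorem 1.17]), the class of (4) is zero.

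The algebra $B=H$ has $qMq$ as a full corner. So it is admissible with $\rk K_0(H)=\Lambda_q$, and (5) holds.

Now suppose that $I$ lies in an AF algebra $L\subset M$. We may replace $L$ by its hereditary subalgebra $\overline{ILI}$, which is again AF. Then $B_0=L+\K(\HH)$ is an AF subalgebra of $H$. Let $\Lambda\subset\Lambda_q$ be a countable subgroup containing $\rk K_0(B_0)$. Apply Lemma 1.3, and pass to the hereditary subalgebra generated by $B_0$. Since $\rk q$ is an order unit for $\Lambda$, we obtain an admissible AF algebra $B_1\supset B_0$ with $\rk K_0(B_1)=\Lambda$. Repeat this, starting from $B_1$, to get an admissible AF algebra $B\supset B_1$ for which $\rk K_0(B)$ contains the countable group $r(\rk K_0(A+B_1))$. As $K_1(B_1)=0$, the map $K_0(A+B_1)\to K_0(C)$ is onto. Hence $K_0(A+B)$ is generated by the images of $K_0(B)$ and $K_0(A+B_1)$, and (5) holds.

\smallskip
{\em Step 2: construction of $\beta$.}

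Take $B$ as in Step 1 and put $D=qBq$. Since $q$ is full, $B$ is the algebra of compact operators on the countably generated Hilbert $D$-module $Bq$. This module is the orthogonal sum of the $A$-invariant submodules
\[
\overline{IBq}\qquad\text{and}\qquad\overline{\HH D}\cong\HH\otimes D,
\]
and $A$ acts on the second by $\pi\otimes1$. So the Busby map of (4) has the form $\tau=\tau_0\oplus(\pi\otimes1)$.

Write $\sim$ for unitary equivalence modulo compact operators. Since the class of $\tau$ is zero, there are representations $\sigma,\sigma'$ of $C$ on Hilbert $D$-modules with $\tau\oplus\sigma\sim\sigma'$. By Fact 1.5(c),
\[
\tau\sim\tau\oplus\sigma\oplus(\pi\otimes1)\sim\sigma'\oplus(\pi\otimes1)\sim\pi\otimes1.
\]
A unitary $\HH\otimes D\to Bq$ implementing this equivalence gives $\beta$ and the elements $b(a)$.

\smallskip
{\em Step 3: $C$ is quasidiagonal.}

The natural map from $A+B$ to $\mathcal M(B)\oplus C$ is injective. By (3) it carries $a-b(a)$ to $(\beta(\pi(a)\otimes1),\,a+I)$. So $a\mapsto a-b(a)$ is a $*$-homomorphism with kernel $I$. Thus $C$ embeds in $M$. $\Box$

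\hd{Corollary 3.3} {\em There are finite rank projections $P_n\nearrow1$ on $\HH$ such that the projections $p_n=\beta(P_n\otimes1)$ form an approximate unit for $B$ and satisfy $\|[p_n,a]\|\to0$ for all $a\in A$.}

\hd{Proof} Choose $P_n$ by Fact 1.5(b). By (3), $[p_n,a]=\beta([P_n,\pi(a)]\otimes1)+[p_n,b(a)]$. $\Box$

\sect{Section 4: The Factorization Theorem}

\hd{Theorem 4.1} {\em If $A$ is residually UCT and $\varphi:A\to M$ is a $*$-homomorphism, then every finite subset of $\varphi(A)$ is arbitrarily close to a finite dimensional subalgebra of $M$.}

\hd{Proof} Suppose not. Then the zero ideal is bad for some $F$ and $\epsilon$. The closed union of a chain of bad ideals is the closed union of an increasing sequence from the chain, so it is bad by Lemma 1.8. Zorn's lemma gives a maximal bad ideal. Passing to the quotient, we may assume that {\em the zero ideal is the only bad ideal of $A$}.

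Choose $\varphi:A\to M$ with $\dd(\varphi)\ge\epsilon$. Its kernel is bad, so $\varphi$ is injective and we identify $A$ with its image. In particular $A$ is quasidiagonal. Put $I_q=A\cap J_q$. The nonzero ideals of this form make up a nonempty chain.

We will find $q$ of infinite rank with $0\ne I_q\ne A$ such that the projections $p_m$ of Corollary 3.3 satisfy
\begin{equation}\tag{6}
\limsup_m\dd(p_m\varphi p_m)<\epsilon.
\end{equation}
This is enough. The maps $(1-p_m)\varphi(1-p_m)$ are asymptotically multiplicative, and they tend to zero on $I_q\subset B$. Since $I_q$ is not bad, Lemma 1.8 gives
\[
\limsup_m\dd\big((1-p_m)\varphi(1-p_m)\big)<\epsilon.
\]
The sum of the two compressions converges to $\varphi$ on $F$. So (2) and (6) give $\dd(\varphi)<\epsilon$, a contradiction.

\smallskip
{\em Case 1: the nonzero ideals $I_q$ have nonzero intersection.}

Take a positive element $h$ of norm one in the intersection, and a spectral projection $e$ of $h$ at $1/2$. Then $I=I_e$ is nonzero, since it contains $(h-1/2)_+$. If $I_q\ne0$, then $h\in J_q$ and so $e\in J_q$. Thus $I$ has a single scale, and by Proposition 2.2 it lies in an AF subalgebra of $M$. As $\dd(\varphi)>0$, it follows that $I\ne A$.

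We need $q$ of infinite rank with $I_q=I$. If $e$ has infinite rank, take $q=e$. Otherwise let $(a_i)$ be dense in the positive part of $A$. For each $a_i\notin I$, let $f_i$ be a spectral projection of $a_i$ at $\frac12\|a_i+I\|$. Then $f_i\notin J_e$, so $f_i$ has infinite rank. A diagonal argument gives $q$ of infinite rank with $(\rk q)^2\le\rk f_i$ for all these $i$. Then $f_i\notin J_q$, so $\|a_i+J_q\|\ge\frac12\|a_i+I\|$. By density, $I_q=I$.

By Proposition 3.2 we may take $B$ to be AF. The map $p_m\varphi p_m$ has its values in $B$, so $\dd(p_m\varphi p_m)=0$. This proves (6).

\smallskip
{\em Case 2: the nonzero ideals $I_q$ have zero intersection.}

Now the chain has no least element, so $q$ has infinite rank whenever $I_q\ne0$. Put $\eta=\epsilon/10$ and take $\gamma:A\to M_l$, $G$ and $\delta$ from Lemma 2.3. Let $F'=F\cup\{a^*a:a\in F\}$.

By separability the chain contains a decreasing sequence of proper ideals with zero intersection. For each of them take a faithful representation, of infinite multiplicity, of the unitized quotient. The direct sum of these representations is faithful on $A^+$. By Fact 1.5(a), $\gamma$ is within $\eta^2$ on $F'$ of a compression of this sum, and we may assume that the compression involves only finitely many summands. So there is $q$, with $0\ne I_q\ne A$, such that $\gamma$ is within $\eta^2$ on $F'$ of a c.p.c. map vanishing on $I_q$. Apply Section 3 to this $q$.

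Fix $n$ so large that $\alpha=p_n\varphi p_n$ is $(G,\delta)$-multiplicative and
\[
\|[p_n,a]\|<\eta,\qquad\|b(a)(1-p_n)\|<\eta,\qquad a\in F.
\]
For $m>n$ put $Q_m=P_m-P_n$. By (3),
\begin{equation}\tag{7}
\|p_map_m-\alpha(a)-\beta(Q_m\pi(a)Q_m\otimes1)\|<2\eta,\qquad a\in F.
\end{equation}
Let $s$ be the rank of $P_n$, and write $\gamma_s=\gamma\otimes1_s$. By Fact 1.5(a) there is an isometry $V:\mathbb C^l\otimes\mathbb C^s\to(1-P_n)\HH$ with $\|V^*\pi(x)V-\gamma_s(x)\|<2\eta^2$ for $x\in F'$. After a small perturbation, $R=VV^*$ satisfies $R\le Q_m$ for all large $m$. Expanding the square and using Lemma 2.3(a), we get
\[
\|\pi(a)V-V\gamma_s(a)\|^2<7\eta^2,\qquad a\in F.
\]
Since $F$ is self-adjoint, it follows that
\begin{equation}\tag{8}
\|Q_m\pi(a)Q_m-V\gamma_s(a)V^*-(Q_m-R)\pi(a)(Q_m-R)\|<6\eta,\qquad a\in F.
\end{equation}

By (7) and (8), $p_m\varphi p_m$ is within $8\eta$ on $F$ of the orthogonal sum of the two maps
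\[
a\mapsto\alpha(a)+\beta(V\gamma_s(a)V^*\otimes1),\qquad
a\mapsto\beta((Q_m-R)\pi(a)(Q_m-R)\otimes1).
\]
By the choice of $s$, the first is a copy of $\alpha\oplus(\gamma\otimes p_n)$, so Lemma 2.3(b) applies to it. The second takes its values in a matrix algebra. Hence $\dd(p_m\varphi p_m)\le9\eta<\epsilon$ for all large $m$, which proves (6). $\Box$

\hd{Proof of Theorem 0.2}

(1) Replace $A$ by $A^+$ and $\varphi$ by its unital extension. So we may assume that $\varphi(1)=1_k$, and that $F$ is a self-adjoint subset of the unit ball containing $1$. Regard $M_k$ as a corner of $\K$, and fix $0<\eta<\min\{\epsilon/18,1/10\}$.

There are $G$, $\delta$ and $N$ such that $\dd_N(\varphi)<\eta$ for every $(G,\delta)$-multiplicative map $\varphi:A\to\K$. For otherwise there would be an asymptotically multiplicative sequence with $\dd_n(\varphi_n)\ge\eta$. By (1), the $*$-homomorphism it defines would contradict Theorem 4.1.

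So let $D\subset\K$ have dimension at most $N$ and contain $\varphi(F)$ to within $\eta$. It contains a projection $p$ with $\|p-1_k\|<2\eta$. There is a unitary $u\in\K^+$ with $upu^*=1_k$ and $\|u-1\|\le4\eta$. Then $D_1=upDpu^*$ is a unital subalgebra of $M_k$ which contains $\varphi(F)$ to within $9\eta$. Decompose $\mathbb C^k$ into orthogonal irreducible $D_1$-modules, and let $r_i$ be the corresponding projections. They have rank at most $N$ and commute with $D_1$. Hence $\|\varphi(a)-\sum r_i\varphi(a)r_i\|\le18\eta<\epsilon$ for $a\in F$.

\smallskip
(2) Let $F_j$ be increasing finite sets whose union is dense in the unit ball of $A$. Put $G_0=\emptyset$ and $\delta_0=1$. We construct finite subsets $G_j\supset G_{j-1}\cup F_j$ of the unit ball, numbers $0<\delta_j<\delta_{j-1}/2$, finite dimensional algebras $B_j$, and $(G_{j-1},\delta_{j-1})$-multiplicative maps $\theta_j:A\to B_j$, with the following property.

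\begin{quote}
$(*)$\ If $\varphi:A\to M_k$ is $(G_j,\delta_j)$-multiplicative, there is a unital $*$-homomorphism $\lambda:B_j\to M_k$ with $\|\varphi(a)-\lambda\theta_j(a)\|<2^{-j}$ for $a\in F_j$.
\end{quote}

Apply part (1) to $G_{j-1}\cup F_j$ with tolerance $\min\{2^{-j-1},\delta_{j-1}/2\}$. This gives $G_j$, $\delta_j$ and a bound $N$, and we may enlarge $G_j$ and shrink $\delta_j$ as required. For $\varphi$ as in $(*)$, each block $r_i\varphi r_i$ is $(G_{j-1},\delta_{j-1})$-multiplicative. The set of all such maps into matrix algebras of size at most $N$ is totally bounded for the supremum norm on $F_j$. Choose a finite $2^{-j-1}$-net $T_j$ in this set, and let $\theta_j:A\to B_j$ be the direct sum of its members. Replacing each block by a nearby member of $T_j$ gives $(*)$.

Apply $(*)$ to the members of $T_{j+1}$. This gives unital $*$-homomorphisms $\iota_j:B_j\to B_{j+1}$ with $\|\theta_{j+1}(a)-\iota_j\theta_j(a)\|<2^{-j}$ on $F_j$. Let $B$ be the inductive limit. The maps $\theta_j$ converge pointwise to a $*$-homomorphism $\Theta:A\to B$.

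Now let $\Phi:A\to\prod M_{k_n}/\bigoplus M_{k_n}$ be a $*$-homomorphism, with c.p.c. lift $(\varphi_n)$. Choose $j(n)\to\infty$ such that $\varphi_n$ is $(G_{j(n)},\delta_{j(n)})$-multiplicative for all large $n$. Let $\lambda_n:B_{j(n)}\to M_{k_n}$ be given by $(*)$. For fixed $j$ and large $n$, compose $\lambda_n$ with the connecting map $B_j\to B_{j(n)}$. These compositions define compatible $*$-homomorphisms on the $B_j$, and hence a $*$-homomorphism $\lambda:B\to\prod M_{k_n}/\bigoplus M_{k_n}$. For $a\in F_j$ we have $\|\lambda\theta_j(a)-\Phi(a)\|\le2^{1-j}$. Therefore $\lambda\Theta=\Phi$. $\Box$

\hd{Remark 4.2} By $(*)$, to a given accuracy every sufficiently good almost representation is a direct sum of members of one finite list $T$. So to that accuracy there are at most $(k+1)^{|T|}$ unitary equivalence classes in dimension $k$.

\sect{Section 5: Applications}

\hd{Theorem 5.1} {\em For every $l\in\mathbb N$ and $\epsilon>0$ there are $\delta>0$ and $N\in\mathbb N$ with the following property. Let $k$ be arbitrary, and let $x_1,\dots,x_l\in M_k$ be Hermitian contractions with $\|[x_i,x_j]\|<\delta$. Then $\mathbb C^k$ is an orthogonal sum of subspaces of dimension at most $N$, with respect to which each $x_i$ is within $\epsilon$ of a block diagonal matrix.}

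\hd{Proof} Suppose that for some $\epsilon$ there are counterexamples $(x_{i,n})_i$ with $\delta=1/n$ and $N=n$. They define a $*$-homomorphism $C([-1,1]^l)\to\prod M_{k_n}/\bigoplus M_{k_n}$. A c.p.c. lift $(\varphi_n)$ satisfies $\|\varphi_n(t_i)-x_{i,n}\|\to0$, where the $t_i$ are the coordinate functions. This contradicts Theorem 0.2(1). $\Box$

\medskip
Type I algebras and inductive limits of subhomogeneous algebras are residually UCT when separable, since both classes are closed under quotients. Here are some further examples. We use the Rohlin property in the sense of [Br, Definition 2.1].

\hd{Proposition 5.2} {\em The following algebras are residually UCT, so that Theorem 0.2 applies to them.
\begin{enumerate}
\item[(a)] $A\times_\alpha\Z$, where $A$ is unital and residually UCT (for instance AF) and $\alpha$ has the Rohlin property.
\item[(b)] $C(X)\rtimes\Gamma$, where $\Gamma$ is a countable amenable group acting freely on a compact metrizable space $X$.
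\item[(c)] $C^*(\Gamma)$, where $\Gamma$ is a finitely generated nilpotent group.
\end{enumerate}}

\hd{Proof} (a) Let $E$ be the canonical expectation onto $A$. Then $E(x)$ is a limit of sums $\sum exe$, where $e$ runs over the projections in a system of tall Rohlin towers. So $E(J)\subset J$ for every ideal $J$, and Fej\'er summation gives $J=(J\cap A)\times_\alpha\Z$. Every quotient is thus a crossed product by $\Z$ of a quotient of $A$.

(b) Every quotient has the form $C(Y)\rtimes\Gamma$ with $Y$ closed and invariant ([Si]). These algebras satisfy the UCT ([Tu]).

(c) Subgroups of $\Gamma$ satisfy the ascending chain condition, so we may assume the result for all proper quotients of $\Gamma$. It is enough to show that each nonzero quotient $Q$ of $C^*(\Gamma)$ has a nonzero ideal satisfying the UCT. Indeed, Zorn's lemma gives an ideal of $Q$ which is maximal among those satisfying the UCT, and by closure under extensions it must then be $Q$.

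Call $P\in\operatorname{Prim}Q$ faithful if $u_g-1\notin P$ for all $g\ne1$, where $u_g\in Q$ is the image of $g$. Suppose first that the faithful ideals are not dense. By Baire's theorem there is $g\ne1$ such that $\{P:u_g-1\in P\}$ contains a nonempty open set. The corresponding ideal of $Q$ is isomorphic to an ideal in a quotient of $C^*(\Gamma/\langle\!\langle g\rangle\!\rangle)$, so it satisfies the UCT.

Suppose now that the faithful ideals are dense. Each of them is maximal ([MR]), and so, by amenability of $\Gamma$, is the kernel of an extreme trace $\tau_P$. These traces form a faithful family on $Q$. They vanish off the subgroup $\Gamma_0$ of elements with finite conjugacy class ([Ho], [CM]). The group $\Gamma_0$ is virtually abelian and $\Gamma/\Gamma_0$ is torsion free. Choose a series $\Gamma_0\lhd\Gamma_1\lhd\dots\lhd\Gamma_m=\Gamma$ with infinite cyclic quotients, and let $Q_i\subset Q$ be the image of $C^*(\Gamma_i)$. There is a natural surjection $Q_i\rtimes\Z\to Q_{i+1}$. The pullbacks of the $\tau_P$ factor through the faithful expectation onto $Q_i$, so this surjection is injective. Since $Q_0$ is of type I, $Q$ satisfies the UCT. $\Box$

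\medskip
The proof of Theorem 5.1 now gives the following, which applies in particular to genuine unitary representations.

\hd{Corollary 5.3} {\em Let $\Gamma=\langle S\mid R\rangle$ be a finitely presented group which is nilpotent or virtually abelian, and let $\epsilon>0$. There are $\delta>0$ and $N$ such that, in every dimension, unitary matrices $(u_s)_{s\in S}$ satisfying the relations $R$ to within $\delta$ are within $\epsilon$ of simultaneously block diagonal matrices with blocks of size at most $N$.}

\medskip
We return to the question with which we began.

\hd{Corollary 5.4} {\em Let $A$ be residually UCT. Then $A$ is AF embeddable if and only if it is quasidiagonal. If $A$ is unital, the same holds for $A\times_\alpha\Z$ for every automorphism $\alpha$.}

\hd{Proof} Subalgebras of AF algebras are quasidiagonal. If $A$ is quasidiagonal, it embeds in some $\prod M_{k_n}/\bigoplus M_{k_n}$, so $\Theta$ is injective.

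For the crossed product we use the tensoring argument of [Br, Lemma 1.3 and Example 2.2]. The universal UHF algebra $\mathcal U$ has an automorphism $\sigma$ with the Rohlin property and an AF embeddable crossed product, and
\[
A\times_\alpha\Z\subset(A\otimes\mathcal U)\times_{\alpha\otimes\sigma}\Z\subset(A\times_\alpha\Z)\otimes(\mathcal U\times_\sigma\Z).
\]
If $A\times_\alpha\Z$ is quasidiagonal, then so is the middle algebra. That algebra is residually UCT by Proposition 5.2(a), and hence AF embeddable. $\Box$

\hd{Remark 5.5} For a quasidiagonal algebra, the conclusion of Theorem 0.2(2) forces exactness. So it fails, for example, for the full C$^*$-algebra of a nonabelian free group. Also, the conclusion of Theorem 0.2(1) passes to quotients, and every algebra is a quotient of its cone, which satisfies the UCT. Assuming the UCT for $A$ alone would therefore be the same as not assuming it at all. We do not know whether Theorem 0.2 holds for all separable nuclear C$^*$-algebras.

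\begin{thebibliography}{CGSTW}
\bibitem[AAP]{AAP} C. A. Akemann, J. Anderson and G. K. Pedersen, {\em Excising states of C$^*$-algebras}, Canad. J. Math. 38 (1986).
\bibitem[Bl]{Bl} B. Blackadar, {\em K-theory for operator algebras}, 2nd ed., Cambridge Univ. Press, 1998.
\bibitem[BK]{BK} B. Blackadar and E. Kirchberg, {\em Generalized inductive limits of finite-dimensional C$^*$-algebras}, Math. Ann. 307 (1997).
\bibitem[Br]{Br} N. P. Brown, {\em AF embeddability of crossed products of AF algebras by the integers}, J. Funct. Anal. 160 (1998).
\bibitem[BD]{BD} N. P. Brown and M. Dadarlat, {\em Extensions of quasidiagonal C$^*$-algebras and K-theory}, arXiv:math/0008182.
\bibitem[BO]{BO} N. P. Brown and N. Ozawa, {\em C$^*$-algebras and finite-dimensional approximations}, Amer. Math. Soc., 2008.
\bibitem[CM]{CM} A. L. Carey and W. Moran, {\em Characters of nilpotent groups}, Math. Proc. Cambridge Philos. Soc. 96 (1984).
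\bibitem[CGSTW]{CGSTW} J. Carri\'on, J. Gabe, C. Schafhauser, A. Tikuisis and S. White, {\em Classifying $*$-homomorphisms I: unital simple nuclear C$^*$-algebras}, arXiv:2307.06480.
\bibitem[Da1]{Da1} M. Dadarlat, {\em On the approximation of quasidiagonal C$^*$-algebras}, J. Funct. Anal. 167 (1999).
\bibitem[Da2]{Da2} M. Dadarlat, {\em Residually finite dimensional C$^*$-algebras and subquotients of the CAR algebra}, Math. Res. Lett. 8 (2001).
\bibitem[DE]{DE} M. Dadarlat and S. Eilers, {\em On the classification of nuclear C$^*$-algebras}, Proc. London Math. Soc. 85 (2002).
\bibitem[Dav]{Dav} K. R. Davidson, {\em Almost commuting Hermitian matrices}, Math. Scand. 56 (1985).
\bibitem[EHS]{EHS} E. Effros, D. Handelman and C.-L. Shen, {\em Dimension groups and their affine representations}, Amer. J. Math. 102 (1980).
\bibitem[ES]{ES} D. Enders and T. Shulman, {\em Almost commuting matrices, cohomology, and dimension}, Ann. Sci. \'Ec. Norm. Sup\'er. 56 (2023).
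\bibitem[Ga]{Ga} J. Gabe, {\em Traceless AF embeddings and unsuspended E-theory}, Geom. Funct. Anal. 30 (2020).
\bibitem[Ho]{Ho} R. Howe, {\em On representations of discrete, finitely generated, torsion-free, nilpotent groups}, Pacific J. Math. 73 (1977).
\bibitem[HW]{HW} S. Hua and S. White, {\em Uniqueness for embeddings of nuclear C$^*$-algebras into type II$_1$ factors}, arXiv:2601.08779.
\bibitem[Ka]{Ka} G. G. Kasparov, {\em Hilbert C$^*$-modules: theorems of Stinespring and Voiculescu}, J. Operator Theory 4 (1980).
\bibitem[Li1]{Li1} H. Lin, {\em Almost commuting selfadjoint matrices and applications}, Fields Inst. Commun. 13 (1997).
\bibitem[Li2]{Li2} H. Lin, {\em Stable approximate unitary equivalence of homomorphisms}, J. Operator Theory 47 (2002).
\bibitem[MR]{MR} C. C. Moore and J. Rosenberg, {\em Groups with $T_1$ primitive ideal spaces}, J. Funct. Anal. 22 (1976).
\bibitem[Oz]{Oz} N. Ozawa, {\em Homotopy invariance of AF-embeddability}, Geom. Funct. Anal. 13 (2003).
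\bibitem[Pi]{Pi} M. Pimsner, {\em Embedding some transformation group C$^*$-algebras into AF-algebras}, Ergodic Theory Dynam. Systems 3 (1983).
\bibitem[RS]{RS} J. Rosenberg and C. Schochet, {\em The K\"unneth theorem and the universal coefficient theorem for Kasparov's generalized K-functor}, Duke Math. J. 55 (1987).
\bibitem[Sa]{Sa} N. Salinas, {\em Relative quasidiagonality and KK-theory}, Houston J. Math. 18 (1992).
\bibitem[Sc1]{Sc1} C. Schafhauser, {\em A new proof of the Tikuisis--White--Winter theorem}, J. Reine Angew. Math. 759 (2020).
\bibitem[Sc2]{Sc2} C. Schafhauser, {\em Subalgebras of simple AF-algebras}, Ann. of Math. 192 (2020).
\bibitem[Sc3]{Sc3} C. Schafhauser, {\em On the AF embedding problem}, arXiv:2611.27471.
\bibitem[Si]{Si} A. Sierakowski, {\em The ideal structure of reduced crossed products}, M\"unster J. Math. 3 (2010).
\bibitem[Sp]{Sp} J. Spielberg, {\em Embedding C$^*$-algebra extensions into AF algebras}, J. Funct. Anal. 81 (1988).
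\bibitem[Tu]{Tu} J.-L. Tu, {\em La conjecture de Baum--Connes pour les feuilletages moyennables}, K-Theory 17 (1999).
\bibitem[Vo1]{Vo1} D. Voiculescu, {\em Asymptotically commuting finite rank unitary operators without commuting approximants}, Acta Sci. Math. (Szeged) 45 (1983).
\end{thebibliography}

\end{document}
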